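\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathrm M}
\newcommand{\A}{\mathrm A}
\newcommand{\RF}{\mathrm{RF}}
\newcommand{\ind}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title{Littlewood--Paley inequalities for arbitrary polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to epsilon losses, the growth in $N$ of the constant in Rubio de Francia's inequality for $N$ disjoint convex polyhedra in $\R^n$, in every dimension and for all $p\geq4$. The polyhedra have boundedly many facets and are otherwise arbitrary in size, shape and orientation. For Fourier series in three variables we find the sharp exponent for all $p\geq 2$. As an application we obtain a power saving over the elementary bound for the $L^4$ multiplier norm of a convex polyhedron in $\R^3$ with $N$ faces. The proof rests on a maximal theorem: composing several directional maximal operators, and then taking a supremum over $N$ such compositions, costs only one power of $N^{\frac{n-2}{2(n-1)}}$ on $L^2(\R^n)$.
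\end{abstract}

\maketitle

\section{Main results, motivation, earlier work and methods}

This article concerns Fourier projections onto convex polyhedra. Rubio de Francia's inequality for disjoint frequency boxes fails once the boxes may be rotated. We quantify this failure in Euclidean spaces of any dimension.

\subsection{Main results}
Let $n\geq2$. An \emph{$m$-polyhedron} is an intersection of $m$ open half-spaces of $\R^n$; it may be unbounded. For $P\subset\R^n$ write $\widehat{S_Pf}=\ind_P\widehat f$. Let $\RF_{n,m,p}(N)$ be the least constant such that
\begin{equation}\label{e:rf}
\bigg\|\Big(\sum_{j=1}^N|S_{P_j}f|^2\Big)^{\frac12}\bigg\|_{L^p(\R^n)}\leq \RF_{n,m,p}(N)\,\|f\|_{L^p(\R^n)}
\end{equation}
whenever $P_1,\ldots,P_N$ are pairwise disjoint $m$-polyhedra. Set
\[
\sigma_n(p)=\frac12-\frac{n}{(n-1)p}.
\]
Our main result identifies $\sigma_n(p)$ as the growth exponent.

\begin{theorem}\label{t:main}
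Let $n\geq2$, $m\geq n+1$ and $4\leq p<\infty$. For every $\eta>0$,
\[
N^{\sigma_n(p)}\lesssim \RF_{n,m,p}(N)\lesssim N^{\sigma_n(p)+\eta},
\]
with constants depending only on $n,m,p,\eta$. The lower bound holds for all $2\leq p<\infty$.
\end{theorem}

Interpolation and H\"older's inequality give the exponent $\frac12-\frac1p$. For tetrahedra in $\R^3$ and $p=4$ this is $\frac14$, while the true exponent is $\frac18$. The upper bound of Theorem~\ref{t:main} appears to be new for every $n\geq3$.

Interpolating with $p=2$ settles the remaining exponents in the plane. For $n\geq3$ and $2<p<4$ it leaves a gap, which we do not close. The obstacle is of Kakeya type; see Remark~\ref{r:kakeya}. For Fourier series in three variables the recent Kakeya maximal theorem \cite{OAI} removes this obstacle, and we obtain the whole range.

\begin{theorem}\label{t:torus}
Let $m\geq4$, $2\leq p<\infty$, $\eta>0$, and let $R\geq2$ be an integer. If $P_1,\ldots,P_N\subset[-R,R]^3$ are pairwise disjoint $m$-polyhedra, then
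\[
\bigg\|\Big(\sum_{j=1}^N\Big|\sum_{\xi\in P_j\cap\Z^3}\widehat f(\xi)e^{2\pi ix\cdot\xi}\Big|^2\Big)^{\frac12}\bigg\|_{L^p(\T^3)}
\lesssim R^\eta N^{\max(0,\frac12-\frac3{2p})}\|f\|_{L^p(\T^3)}.
\]
The constant depends only on $m,p,\eta$, and the exponent of $N$ cannot be lowered.
\end{theorem}

No other result of this paper depends on the preprint \cite{OAI}.

Theorem~\ref{t:main} also applies to a single convex polyhedron in $\R^3$ with many faces. Triangulation and interpolation bound its $L^4$ multiplier norm by $N^{\frac12+\eta}$, where $N$ is the number of faces. We know of no better bound in the literature.

\begin{theorem}\label{t:convex}
Let $P\subset\R^3$ be a bounded convex polyhedron with at most $N$ faces. For every $\eta>0$,
\[
\|S_P\|_{L^4(\R^3)}\lesssim_\eta N^{\frac38+\eta}.
\]
There are such polyhedra with $\|S_P\|_{L^4(\R^3)}\gtrsim N^{\frac14}$.
\end{theorem}

We expect $\frac14$ to be the correct exponent here, but do not prove it.

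The three theorems share one geometric input. For $v\in\R^n\setminus\{0\}$ let
\[
\M_vf(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x-tv)|\,dt .
\]

\begin{theorem}\label{t:max}
Let $n\geq2$, $m\geq1$, $1<q\leq2$ and $\eta>0$. For arbitrary nonzero vectors $v_{j,i}\in\R^n$,
\[
\Big\|\max_{1\leq j\leq N}\M_{v_{j,1}}\cdots\M_{v_{j,m}}f\Big\|_{L^q(\R^n)}\lesssim N^{\frac{n-q}{(n-1)q}+\eta}\|f\|_{L^q(\R^n)},
\]
with a constant depending only on $n,m,q,\eta$.
\end{theorem}

What matters to us is that the exponent does not depend on $m$. In particular, the theorem covers the maximal function over all boxes having one of $N$ prescribed orientations.

\subsection{Motivation}
The classical approach to the disc and polygon multipliers \cite{Fef73,Cor77} cuts the multiplier into flat pieces and estimates the square function of the pieces. For the ball, the pieces are congruent and their normals are equidistributed. A general convex body offers no such regularity. The pieces may have unrelated sizes and eccentricities, and their number is the only available parameter. Inequality \eqref{e:rf} is the square function estimate needed in that generality, and Theorem~\ref{t:convex} shows how it is used.

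\subsection{Background}
Rubio de Francia \cite{RdF} proved \eqref{e:rf} for disjoint intervals and $2\leq p<\infty$, with a constant independent of $N$. Journ\'e \cite{Jou} extended this to boxes with sides parallel to the axes. Fefferman's construction \cite{Fef71} rules out a uniform constant when orientations are arbitrary and $p\neq2$.

In the plane the resulting growth is well understood. C\'ordoba \cite{Cor82} obtained a logarithmic $L^4$ bound for $N$ equal sectors. Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR} proved logarithmic bounds, several of them sharp, for arbitrary sectors and for rectangles pointing in $N$ directions. For such families their estimates are finer than the case $n=2$ of Theorem~\ref{t:main}.

In higher dimensions, Karagulyan and Lacey \cite{KL} considered parallelepipeds built from a set of directions whose maximal operator is bounded. Gan and Wu \cite{GW} extended C\'ordoba's theorem to conical regions of equal aperture. Neither work addresses the growth in $N$ for arbitrary configurations.

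The operator of Theorem~\ref{t:max} with $m=1$ has a long history. Katz \cite{Katz} found its $L^2$ norm in the plane. Averages of one fixed length along arbitrary directions were treated by Demeter \cite{Dem} for $n=3$, and by Di Plinio and Parissis \cite{DP21} for all $n$. With all lengths allowed, the sharp exponent was obtained by Kim \cite{Kim} for equidistributed directions, and recently by Di Plinio and Parissis \cite{DP26} for arbitrary directions in $\R^3$. Kim and Pramanik \cite{KP} proved the corresponding bound for maximal directional Hilbert transforms.

\subsection{Techniques}
As in \cite{CF,Cor82}, we pair the square function with a weight. Each facet of each polyhedron then produces maximal operators along its normal. In the plane every one of them costs a logarithm. In higher dimensions every one costs a power of $N$, so estimating them in succession gives the wrong exponent. We collect all of them into a single operator of the form in Theorem~\ref{t:max}. This is done by applying Bessel's inequality on the level sets of the weight, an argument akin to the Carleson conditions of \cite{KL,ADHPR}.

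To prove Theorem~\ref{t:max}, we partition the directions of the innermost operators so that each hyperplane crosses few classes. Plancherel's theorem converts the crossing bound into almost orthogonality. This mechanism is due to Di Plinio and Parissis \cite{DP21}, who used polynomial partitions. We use instead the simplicial partitions of Matou\v sek \cite{Mat}. On the frequencies that do not cross a simplex, a Poisson average along any direction of the simplex factors exactly into Poisson averages along its vertices. This is a form of the comparison with the strong maximal function found in \cite{NSW,PR}. The factorization is uniform over all lengths, and it removes one operator from the composition. The double induction that results is modelled on multilevel partition trees in range searching.

\subsection{Structure}
Section~\ref{s:prelim} sets up the frequency decomposition, two weighted inequalities and the partition. Theorem~\ref{t:max} is proved in Section~\ref{s:max}. Theorems~\ref{t:main}, \ref{t:torus} and \ref{t:convex} follow in Sections~\ref{s:main}, \ref{s:torus} and \ref{s:convex}.

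\section{Preliminaries}\label{s:prelim}

\subsection{Notation and standing definitions}
Implicit constants may depend on $n,m$, the Lebesgue exponents, and the auxiliary parameters $\eta,a,s$. They never depend on $N$, $R$, the directions or the polyhedra. We write $e(t)=e^{2\pi it}$ and $\|T\|_{L^p}$ for the norm of an operator on $L^p$. Functions on $\T^n$ are identified with periodic functions on $\R^n$.

For $w\geq0$ define
\[
\A_vw(x)=\int_\R w(x-tv)\,\frac{dt}{(1+|t|)^2}.
\]
These operators are self-adjoint, commute with each other, and satisfy
\begin{equation}\label{e:A}
\A_vw\lesssim\M_vw,\qquad \A_vw(x)\leq(1+|t|)^2\A_vw(x-tv).
\end{equation}
If $\ell(\xi)=\xi\cdot v-c$ is affine and $b$ is a Schwartz function on $\R$, the operator with symbol $b\circ\ell$ is
\begin{equation}\label{e:kernel}
b(\ell(D))f(x)=\int_\R\check b(t)e(ct)f(x-tv)\,dt .
\end{equation}

\subsection{Whitney pieces}\label{ss:whitney}
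Let $G$ be $\R^n$ or $\T^n$, with dual group $\widehat G=\R^n$ or $\Z^n$. We are given affine functions $\ell_{j,i}$ with gradients $v_{j,i}\neq0$, for $1\leq j\leq N$ and $1\leq i\leq m$, such that the sets
\[
P_j=\{\xi\in\widehat G:\ \ell_{j,i}(\xi)>0\text{ for all }i\}
\]
are pairwise disjoint. Fix a real $\phi\in C_c^\infty((\frac12,2))$ with $\sum_{k\in\Z}\phi(2^{-k}t)^2=1$ for $t>0$.

We also need a variant of $\phi$ whose kernel has compact support. Fix a large number $a$ and put $L=N^{1/a}$. Take a nonnegative $\chi\in C_c^\infty((-1,1))$ equal to $1$ near the origin, and define $\psi$ by
\[
\check\psi=\chi(\cdot/L)\check\phi-c\chi,
\]
where $c$ is chosen so that $\psi(0)=0$. Then $\check\psi$ is supported in $[-L,L]$. Since $\check\phi$ is a Schwartz function with mean zero, every Schwartz seminorm of $\phi-\psi$ is $O(L^{-a})=O(1/N)$. In particular $|\phi(t)-\psi(t)|\lesssim N^{-1}\min(|t|,|t|^{-1})$, and hence
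\begin{equation}\label{e:psi}
\sum_{k\in\Z}|\psi(2^{-k}t)|^2\leq\ind_{(0,\infty)}(t)+O(1/N),\qquad t\in\R.
\end{equation}
For $k\in\Z^m$ set
\[
\Phi_{j,k}=\prod_{i=1}^m\phi(2^{-k_i}\ell_{j,i}(D)),\quad
\Psi_{j,k}=\prod_{i=1}^m\psi(2^{-k_i}\ell_{j,i}(D)),\quad
\A_{j,k}=\prod_{i=1}^m\A_{2^{-k_i}v_{j,i}}.
\]
The disjointness of the polyhedra enters through the next proposition.

\begin{proposition}\label{p:bessel}
Let $\mathcal K\subset\Z^m$ and let $w_1,\ldots,w_N$ be bounded nonnegative Borel functions on $G$. Put $W=\max_j\sup_{k\in\mathcal K}\A_{j,k}w_j$. Then, for Schwartz $f$,
\[
\sum_{j=1}^N\sum_{k\in\mathcal K}\int_G|\Phi_{j,k}\Psi_{j,k}f|^2w_j\lesssim N^{\frac{2m}a}\int_G|f|^2W .
\]
\end{proposition}

\begin{proof}
By \eqref{e:kernel} and Cauchy--Schwarz, $|\Phi_{j,k}g|^2\lesssim\A_{j,k}|g|^2$. The left side is therefore at most a constant times
\begin{equation}\label{e:layers}
\int_0^\infty\sum_{j,k}\int_{\{\A_{j,k}w_j>\lambda\}}|\Psi_{j,k}f|^2\,dx\,d\lambda .
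\end{equation}
The value $\Psi_{j,k}f(x)$ involves $f$ only at the points $y=x-\sum_it_i2^{-k_i}v_{j,i}$ with $|t_i|\leq L$. At such points \eqref{e:A} gives $\A_{j,k}w_j(x)\leq(2L)^{2m}W(y)$. So in \eqref{e:layers} we may replace $f$ by $f\ind_{U_\lambda}$, where $U_\lambda=\{(2L)^{2m}W>\lambda\}$.

By \eqref{e:psi}, the squared moduli of the symbols of all the $\Psi_{j,k}$ add up to at most
\[
\sum_{j=1}^N\big(\ind_{P_j}+O(1/N)\big)\lesssim1 .
\]
Plancherel's theorem now bounds \eqref{e:layers} by a constant times
\[
\int_0^\infty\int_{U_\lambda}|f|^2\,dx\,d\lambda=(2L)^{2m}\int_G|f|^2W. \qedhere
\]
\end{proof}

The pieces of one polyhedron are summed by classical weighted theory.

\begin{lemma}\label{l:lp}
Let $G=\R^n$, $s>1$, and let $w\geq0$ be bounded. For each $j$ and any finitely many functions $g_k\in L^2(\R^n)$,
\[
\int\Big|\sum_k\Phi_{j,k}g_k\Big|^2w\lesssim\sum_k\int|\Phi_{j,k}g_k|^2\,\big(\M_{v_{j,m}}\cdots\M_{v_{j,1}}w^s\big)^{\frac1s}.
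\]
\end{lemma}

\begin{proof}
Let $\ell$ be affine with gradient $v\neq0$, and put $u=(\M_vw^s)^{1/s}$, so that $w\leq u$ almost everywhere. On each line parallel to $v$, either $u$ vanishes or it is an $A_1$ weight with constant depending only on $s$ \cite{CR}. Suppose that $h_l$ has spectrum in $\{2^{l-1}\leq\ell\leq2^{l+1}\}$ for each $l\in\Z$. After a modulation, the weighted Littlewood--Paley inequality \cite{Kur} on these lines gives
\[
\int\Big|\sum_lh_l\Big|^2w\leq\int\Big|\sum_lh_l\Big|^2u\lesssim\sum_l\int|h_l|^2u .
\]
Apply this to the sum in $k_1$ with $\ell=\ell_{j,1}$, then to the sum in $k_2$ with $\ell=\ell_{j,2}$ and the new weight, and so on.
\end{proof}

\subsection{Simplicial partition of directions}
We quote the Partition Theorem of Matou\v sek \cite{Mat}. Given $N$ distinct points of $\R^d$, $d\geq2$, and an integer $2\leq h<N$, the points can be divided into classes of size between $h$ and $2h$ with the following property. Each class lies in a relatively open simplex, possibly unbounded or of lower dimension, and every hyperplane crosses $O_d((N/h)^{1-1/d})$ of these simplices. Here a hyperplane \emph{crosses} a simplex if it meets the simplex without containing it.

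\begin{proposition}\label{p:partition}
Let $r\geq2$, $N\geq2r$, and $v_1,\ldots,v_N\in\R^{n-1}\times\{1\}$, repetitions being allowed. One can divide $\{1,\ldots,N\}$ into at most $r$ classes $J$, and choose finite sets $E_J\subset\R^{n-1}\times\{1\}$, with the following properties.
\begin{itemize}
\item[1.] $\#J\leq3N/r$ and $\#E_J\lesssim_n1$, and $v_j$ lies in the convex hull of $E_J$ for all $j\in J$.
\item[2.] The cones $\Gamma_J=\{\xi\in\R^n:\ \min_{u\in E_J}\xi\cdot u<0<\max_{u\in E_J}\xi\cdot u\}$ satisfy
\[
\sum_J\ind_{\Gamma_J}\lesssim_n r^{\frac{n-2}{n-1}} .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Put $h=\lceil N/r\rceil$. If $n=2$, order the points and take consecutive blocks of size between $h$ and $2h$, with $E_J$ the endpoints of the block.

Let $n\geq3$, and suppose first that the points are distinct. Apply the Partition Theorem with $d=n-1$. Intersect the closure of each simplex with a fixed cube containing the points in its interior, and let $E_J$ be the vertex set of the resulting polytope. If $\xi\in\Gamma_J$, then the hyperplane $\{y:\xi\cdot(y,1)=0\}$ crosses the simplex of $J$. This gives both properties.

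If there are repetitions, approximate the points by distinct ones. Pass to a subsequence along which the classes are constant and the vertices converge. Property 2 survives in the limit, because $\Gamma_J$ is defined by strict inequalities.
\end{proof}

\section{Iterated maximal operators along arbitrary directions}\label{s:max}

In this section we prove Theorem~\ref{t:max}. We begin with the factorization described in the introduction.

\begin{lemma}\label{l:poisson}
Let $v\neq0$ lie in the convex hull of the nonzero vectors $u_1,\ldots,u_h$, and let $\Gamma=\{\xi:\min_l\xi\cdot u_l<0<\max_l\xi\cdot u_l\}$. For every nonnegative $f\in L^2(\R^n)$,
\[
\M_vf\leq\pi\,\M_v(S_\Gamma f)+\pi\,\M_{u_1}\cdots\M_{u_h}(f-S_\Gamma f)\quad\text{almost everywhere}.
\]
\end{lemma}

\begin{proof}
Let $\mathrm P_u$ be the operator with symbol $e^{-2\pi|\xi\cdot u|}$, that is,
\[
\mathrm P_ug(x)=\frac1\pi\int_\R g(x-tu)\,\frac{dt}{1+t^2}.
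\]
Then $|\mathrm P_{tu}g|\leq\M_ug$ almost everywhere for each $t\geq0$. Since $f\geq0$, we also have $\M_vf\leq\pi\sup_t\mathrm P_{tv}f$, the supremum being over positive rationals.

Write $v=\sum_l\lambda_lu_l$ with $\lambda_l\geq0$. If $\xi\notin\Gamma$, no two of the numbers $\xi\cdot u_l$ have opposite signs, so $|\xi\cdot v|=\sum_l\lambda_l|\xi\cdot u_l|$. Consequently
\[
\mathrm P_{tv}f=\mathrm P_{tv}S_\Gamma f+\mathrm P_{t\lambda_1u_1}\cdots\mathrm P_{t\lambda_hu_h}(f-S_\Gamma f),
\]
and the lemma follows.
\end{proof}

\subsection{The recursive estimate}
Let $K_m(N)$ be the supremum of the $L^2$ norms of the operators in Theorem~\ref{t:max}, over all choices of at most $N$ tuples of $m$ directions. Put $K_0(N)=1$ and $\alpha=\frac{n-2}{2(n-1)}$. We claim that, for $m\geq1$, $r\geq2$ and $N\geq2r$,
\begin{equation}\label{e:rec}
K_m(N)\leq C_n\Big[r^\alpha K_m(3N/r)+r^{\frac12}K_{m-1}(N)\Big].
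\end{equation}

\begin{proof}[Proof of \eqref{e:rec}]
Write the $j$th composition as $\mathrm L_j\M_{v_j}$, where $v_j=v_{j,m}$ and $\mathrm L_j$ is the composition of the other $m-1$ operators. After a rotation and a rescaling of each vector, all the $v_j$ lie in $\R^{n-1}\times\{1\}$. Apply Proposition~\ref{p:partition} to them.

We may assume $f\geq0$. Let $\M_J$ be the composition, in any fixed order, of the operators $\M_u$ with $u\in E_J$, and put
\[
F=\max_J\M_J(f-S_{\Gamma_J}f).
\]
Each $\mathrm L_j$ is monotone and sublinear, so Lemma~\ref{l:poisson} yields
\[
\max_j\mathrm L_j\M_{v_j}f\leq\pi\bigg(\sum_J\Big[\max_{j\in J}\mathrm L_j\M_{v_j}(S_{\Gamma_J}f)\Big]^2\bigg)^{\frac12}+\pi\max_j\mathrm L_jF .
\]

\subsubsection*{The crossing frequencies}
Each class has at most $3N/r$ elements. By Plancherel's theorem and property 2, the square function on the right has $L^2$ norm at most
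\[
K_m(3N/r)\Big(\sum_J\|S_{\Gamma_J}f\|_2^2\Big)^{\frac12}\lesssim_nr^\alpha K_m(3N/r)\|f\|_2 .
\]

\subsubsection*{The remaining frequencies}
There are at most $r$ classes, and each $\M_J$ is a composition of $O_n(1)$ operators that are uniformly bounded on $L^2$. Hence $\|F\|_2\lesssim_nr^{1/2}\|f\|_2$. The function $F$ does not depend on $j$, so $\|\max_j\mathrm L_jF\|_2\leq K_{m-1}(N)\|F\|_2$. This proves \eqref{e:rec}.
\end{proof}

\begin{proof}[Proof that \eqref{e:rec} implies Theorem~\ref{t:max}]
Fix $\eta>0$ and choose $r\geq6$ so large that $C_nr^\alpha(3/r)^{\alpha+\eta}\leq\frac12$. Assume that $K_{m-1}(N)\lesssim N^{\alpha+\eta}$, as is the case for $m=1$. By \eqref{e:rec}, the quantity $\tau(N)=K_m(N)N^{-\alpha-\eta}$ satisfies
\[
\tau(N)\leq\tfrac12\tau(3N/r)+O(1),\qquad N\geq2r .
\]
It is bounded for $1\leq N<2r$, because $K_m(N)\lesssim N^{1/2}$. Hence $\tau$ is bounded. Induction on $m$ proves the theorem for $q=2$.

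On $L^{q_0}$, $q_0>1$, the operator has norm $O(N^{1/q_0})$. The exponent $\frac{n-q}{(n-1)q}$ is affine in $1/q$, and equals $1$ at $q=1$ and $\alpha$ at $q=2$. Marcinkiewicz interpolation between $L^2$ and $L^{q_0}$, with $q_0$ close to $1$, gives the other cases.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

\subsection{The upper bound}
We use the notation of \S\ref{ss:whitney} with $G=\R^n$, and take $f$ to be a Schwartz function.

\subsubsection*{Replacing the projections}
Define $\widetilde S_j=\sum_{k\in\Z^m}\Phi_{j,k}\Psi_{j,k}$. The series applied to $f$ converges in $L^2$, and the symbol of $\widetilde S_j$ is
\[
\prod_{i=1}^m(\ind_{(0,\infty)}-b)\circ\ell_{j,i},\qquad b(t)=\sum_{k\in\Z}[\phi(\phi-\psi)](2^{-k}t).
\]
We have $|b(t)|+|tb'(t)|\lesssim1/N$. Expand the product, and apply the theorems of M.~Riesz and Mikhlin along lines. This gives $\|S_{P_j}-\widetilde S_j\|_{L^p}\lesssim1/N$. Summing over $j$, we see that it suffices to estimate the square function of the $\widetilde S_jf$.

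\subsubsection*{The weighted estimate}
Let $q=(p/2)'$, so that $1<q\leq2$, and fix $1<s<q$. Let $w\geq0$ be continuous and compactly supported, with $\|w\|_q=1$. Put
\[
w_j=\big(\M_{v_{j,m}}\cdots\M_{v_{j,1}}w^s\big)^{\frac1s}.
\]
Lemma~\ref{l:lp}, Fatou's lemma and Proposition~\ref{p:bessel} give
\begin{equation}\label{e:weighted}
\sum_j\int|\widetilde S_jf|^2w\lesssim\sum_{j,k}\int|\Phi_{j,k}\Psi_{j,k}f|^2w_j\lesssim N^{\frac{2m}a}\|f\|_p^2\,\|W\|_q,
\end{equation}
where $W=\sup_{j,k}\A_{j,k}w_j$.

\subsubsection*{Estimating $W$}
By \eqref{e:A} and Jensen's inequality,
\[
W^s\lesssim\max_j\M_{v_{j,1}}\cdots\M_{v_{j,m}}\M_{v_{j,m}}\cdots\M_{v_{j,1}}w^s .
\]
Theorem~\ref{t:max}, applied on $L^{q/s}$ to compositions of length $2m$, yields
\[
\|W\|_q\lesssim N^{\frac{n/q-1/s}{n-1}+\eta}.
\]
As $s\to1$, the fraction in the exponent tends to $\frac{n/q-1}{n-1}=2\sigma_n(p)$. Take the supremum over $w$ in \eqref{e:weighted}, with $s$ close to $1$ and $a$ large. Since $\eta$ is arbitrary, the upper bound follows.

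\begin{remark}
Theorem~\ref{t:max} was applied only to the distinct tuples of facet normals. If there are $N_0$ such tuples, the same proof gives the bound $N^\eta N_0^{\sigma_n(p)}$.
\end{remark}

\subsection{The lower bound}\label{ss:lower}
Let $K$ be large and let $v_1,\ldots,v_N$ be a $1/K$-net of the unit sphere, with $N\sim K^{n-1}$. Put
\[
B_j=\{\xi:|\xi|<K,\ |\xi\cdot v_j|<n\},
\]
and choose open simplices $\Delta_j$ with $B_j\subset\Delta_j\subset C_nB_j$. Pick $\xi_j\in\Z^n$ with $|\xi_j|\lesssim KN$ such that the simplices $P_j=\xi_j+\Delta_j$ are disjoint.

Let $F(x)=K^nF_0(Kx)$, where $\widehat{F_0}\in C_c^\infty$ is nonnegative and equals $1$ on the unit ball. Put $g_j=\pm e(x\cdot\xi_j)F$. For a small $c=c(n)>0$,
\[
|S_{P_j}g_j(x)|=\bigg|\int_{\Delta_j}\widehat F(\xi)e(x\cdot\xi)\,d\xi\bigg|\gtrsim K^{n-1}
\]
whenever $x$ is within $c/K$ of the segment $\{tv_j:|t|\leq c\}$, because then $|x\cdot\xi|\leq\frac1{10}$ on $\Delta_j$. These tubes cover the ball $B(0,c)$.

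Apply the dual of \eqref{e:rf} to the $g_j$ and average over the signs. Khintchine's inequality gives
\[
K^{n-1}\lesssim\RF_{n,m,p}(N)\,N^{\frac12}\|F\|_{p'}\sim\RF_{n,m,p}(N)\,K^{\frac{n-1}2+\frac np}.
\]
Thus $\RF_{n,m,p}(N)\gtrsim N^{\sigma_n(p)}$, and monotonicity extends this to all $N$. The proof of Theorem~\ref{t:main} is complete.

\begin{remark}\label{r:kakeya}
We recall the argument of Meyer and Fefferman \cite{Fef71}, which links the range $2<p<4$ to the Kakeya problem. Let $H_j=\{\xi:\xi\cdot v_j>0\}$, and let $f_1,\ldots,f_N$ have spectra in a common ball. Choose simplices that agree with the $H_j$ on this ball. Translate each simplex, together with the ball, by a vector $\xi_j$, so that different translates are far apart. Applying \eqref{e:rf} to $\sum\pm e(x\cdot\xi_j)f_j$ gives
\[
\Big\|\big(\textstyle\sum_j|S_{H_j}f_j|^2\big)^{\frac12}\Big\|_p\lesssim\RF_{n,m,p}(N)\Big\|\big(\textstyle\sum_j|f_j|^2\big)^{\frac12}\Big\|_p,
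\]
and by density this holds for all $f_j\in L^p$.

Now take $f_j=\ind_{T_j}$, where the $T_j$ are disjoint tubes of any dimensions with directions $v_j$. Let $T_j'$ be $T_j$ shifted along its axis by twice its length. Then $|S_{H_j}f_j|\gtrsim1$ on $T_j'$, and H\"older's inequality yields
\[
\Big|\bigcup_jT_j'\Big|\gtrsim\RF_{n,m,p}(N)^{-\frac{2p}{p-2}}\sum_j|T_j| .
\]
So a bound $O(N^\eta)$ for a single $p>2$ would exclude Kakeya compression by a power of $N$ in $\R^n$.
\end{remark}

\section{Fourier series in three variables}\label{s:torus}

Here we prove Theorem~\ref{t:torus}. The external input is the Nikodym maximal estimate in $\R^3$. For $0<\delta\leq1$, let $\mathcal N_\delta f(x)$ be the supremum of the averages of $|f|$ over tubes of length $1$ and radius $\delta$ centred at $x$. Then
\begin{equation}\label{e:nik}
\|\mathcal N_\delta\|_{L^3(\R^3)}\lesssim_\eta\delta^{-\eta},\qquad\eta>0 .
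\end{equation}
The same bound for the Kakeya maximal operator, from $L^3(\R^3)$ to $L^3(\mathbb S^2)$, is the main theorem of \cite{OAI}. It implies \eqref{e:nik} by the equivalence of the two maximal conjectures \cite{Tao}.

Both \eqref{e:nik} and Theorem~\ref{t:max} transfer to periodic functions. To see this, restrict to averages of bounded length, apply the Euclidean estimate on large cubes, and remove the restriction by monotone convergence.

\subsection{Reduction to logarithmically many scales}
Discard the polyhedra containing no lattice point, so that $N\lesssim R^3$. Let $Q=[-R,R]^3\cap\Z^3$ and let $H$ be an open half-space. Consider the affine functions $\ell$ with $\ell\geq1$ on $Q\cap H$ and $\ell\leq0$ on $Q\setminus H$. They form a nonempty closed polyhedron in $\R^4$ containing no line, which therefore has a vertex. By Cramer's rule, a positive integer multiple of this vertex has integer coefficients of size $O(R^3)$.

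Replace each half-space defining $P_j$ by such a function, and add the six functions $R+1\pm\xi_i$. Any constant function can be replaced by a repetition of one of these six. We are then in the setting of \S\ref{ss:whitney}, with $G=\T^3$ and $m+6$ in place of $m$. Moreover $|v_{j,i}|\lesssim R^3$, and $1\leq\ell_{j,i}\lesssim R^4$ on $P_j\cap\Z^3$.

It follows that $S_{P_j}=\sum_{k\in\mathcal K}\Phi_{j,k}^2$, where $\mathcal K=\{0,\ldots,k_0\}^{m+6}$ and $k_0\sim\log R$. Put $\widetilde S_j=\sum_{k\in\mathcal K}\Phi_{j,k}\Psi_{j,k}$. By \eqref{e:kernel},
\[
\|S_{P_j}-\widetilde S_j\|_{L^p}\lesssim\#\mathcal K/N .
\]
It therefore suffices to bound $\Sigma=\sum_j|\widetilde S_jf|^2$ in $L^{p/2}$.

The spectrum of $\Sigma$ lies in $[-2R,2R]^3$. Hence $\Sigma\lesssim\theta*\Sigma$, where $\theta(x)=R^3(1+R|x|)^{-4}$. For bounded $w\geq0$, Cauchy--Schwarz in $k$ and Proposition~\ref{p:bessel} give
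\begin{equation}\label{e:torusw}
\int\Sigma\,w\lesssim\#\mathcal K\cdot N^{\frac{2(m+6)}a}\int|f|^2\,\mathcal Tw,\qquad\mathcal Tw=\max_j\max_{k\in\mathcal K}\A_{j,k}(\theta*|w|).
\end{equation}

\subsection{Estimating $\mathcal T$}
We claim that, for $1<q\leq\infty$ and all $\eta>0$,
\begin{equation}\label{e:T}
\|\mathcal T\|_{L^q(\T^3)}\lesssim R^\eta N^{\max(0,\frac3{2q}-\frac12)}.
\end{equation}
For $q\leq2$ this follows from \eqref{e:A} and Theorem~\ref{t:max}. For $q=\infty$ it is trivial. By interpolation, only $q=3$ remains.

Let $\Theta$ be the normalized indicator of $B(0,1/R)$, and define
\[
\mathcal Nw=\sup_{|u|\leq CR^3}\A_u(\Theta*|w|).
\]
Since $\theta\lesssim\Theta*\theta$ and convolutions commute, $\mathcal Tw\lesssim\mathcal N^{m+6}(\theta*|w|)$.

Next, $\A_u(\Theta*|w|)(x)$ is at most a constant times $\sum_{l\geq0}2^{-l}\mu_l$. Here $\mu_l$ is the average of $|w|$ over a tube centred at $x$, of radius $1/R$ and of length comparable to $2^l|u|+1/R$. For fixed $l$ these lengths fall into $O(l+\log R)$ dyadic classes, and the eccentricities are $O(2^lR^4)$. Rescaling \eqref{e:nik}, we obtain for small $\eta$
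\[
\|\mathcal N\|_{L^3}\lesssim\sum_{l\geq0}2^{-l}(l+\log R)(2^lR^4)^\eta\lesssim R^{5\eta}.
\]
This proves \eqref{e:T}.

Take $q=(p/2)'$, so that $\frac3{2q}-\frac12=1-\frac3p$. Combining \eqref{e:torusw} with \eqref{e:T}, for $a$ large, proves the estimate of Theorem~\ref{t:torus}.

For sharpness, repeat \S\ref{ss:lower} with $n=3$ and with $F$ periodized. Each $B_j$ contains $\gtrsim K^2$ lattice points, so the computation is unchanged. In that example $R\lesssim N^{3/2}$, so the factor $R^\eta$ cannot compensate for a smaller exponent of $N$.

\section{Convex polyhedra as Fourier multipliers}\label{s:convex}

A \emph{cap} of an open convex set is its intersection with an open half-space. To prove Theorem~\ref{t:convex} we decompose the multiplier into caps and then count the overlap of their sumsets. The decomposition is the hierarchy of Dobkin and Kirkpatrick \cite{DK}, in dual form.

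\begin{lemma}\label{l:dk}
Let $P\subset\R^3$ be a bounded open convex polyhedron with $N$ faces, contained in an open tetrahedron $T$. Suppose that no four of the planes bounding $P$ and $T$ share a point. Then there are convex polyhedra $P=P^0\subset\cdots\subset P^h\subset T$, with $h\lesssim\log N$, such that $P^h$ has $O(1)$ faces. Up to a null set, each $P^{l+1}\setminus P^l$ is a union of at most $N$ pairwise disjoint caps of $P^{l+1}$, each of which is a $16$-polyhedron.
\end{lemma}

\begin{proof}
Each $P^l$ will be the intersection of $T$ with some of the half-spaces defining $P$. Write the faces of $P^l$ as $F_i\subset\{\ell_i=0\}$, with $\ell_i>0$ on $P^l$. Two faces that meet share an edge, so the adjacency graph of the faces is planar. Hence at least half of the faces have at most $11$ neighbours.

If $P^l$ has sufficiently many faces, we can therefore select a fixed proportion of them that are pairwise nonadjacent, have at most $11$ neighbours, and do not lie on $\partial T$. Delete the corresponding half-spaces to obtain $P^{l+1}$. The process stops after $O(\log N)$ steps.

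For a selected face $F_j$, let $C_j$ be the set where $\ell_j<0$ and $\ell_i>0$ for all neighbours $F_i$ of $F_j$. We claim that $\ell_i>0$ on $C_j$ for every $i\neq j$. Otherwise, move along a segment from a relative interior point of $F_j$ to an offending point of $C_j$. Stop at the first point $z$ where some $\ell_i$, $i\neq j$, vanishes. Then $F_i$ is not a neighbour of $F_j$. However, the segment from $z$ to a relative interior point of $F_i$ passes through $F_i\cap F_j$, a contradiction.

Thus the cap $P^{l+1}\cap\{\ell_j<0\}$ equals $C_j\cap T$, which is a $16$-polyhedron. The claim also shows that these caps are disjoint.
\end{proof}

\begin{lemma}\label{l:sums}
Let $Q_1,\ldots,Q_N$ be pairwise disjoint caps of an open convex set $\Omega\subset\R^3$. Then each $\zeta\in\R^3$ belongs to at most $8N$ of the sets $Q_i+Q_j$.
\end{lemma}

\begin{proof}
Let $Q_j=\Omega\cap H_j$, and let $U=\Omega\cap(\zeta-\Omega)$, which we may assume nonempty. Call the half-spaces $H_i$ red and the half-spaces $\zeta-H_j$ blue. A point of $U$ lies in at most one half-space of each colour. We must count the red--blue pairs that meet inside $U$.

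Move the origin to a point of $U$ lying on none of the boundary planes. Discard the at most two half-spaces containing it, at the cost of at most $2N$ pairs. Each remaining half-space has the form $\{x:x\cdot y>1\}$, and we label it by $y$.

For each pair $(y,z)$ to be counted, choose a point $x\in U$ in both half-spaces and on no boundary plane. Then
\begin{equation}\label{e:witness}
x\cdot y>1,\qquad x\cdot z>1,\qquad x\cdot y'<1\quad\text{for every other label }y'.
\end{equation}
These finitely many inequalities are strict. We may therefore perturb the labels so that any three are linearly independent.

Draw each pair $(y,z)$ on the unit sphere as the radial projection of the segment $[y,z]$. By general position, two arcs with a common endpoint meet nowhere else. Suppose that two arcs with four distinct endpoints meet. After exchanging the pairs if necessary, there are $b\in[y,z]$ and $\lambda\geq1$ with $\lambda b\in[y',z']$. For the point $x$ attached to $(y,z)$, \eqref{e:witness} gives both $x\cdot b>1$ and $x\cdot\lambda b<1$, which is impossible.

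We have drawn a planar graph on at most $2N$ vertices. It has at most $6N$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:convex}]
The multiplier norm is lower semicontinuous under almost everywhere convergence of indicators. We may thus perturb $P$ so that Lemma~\ref{l:dk} applies. The operator $S_{P^h}$ has norm $O(1)$. It remains to bound $\sum_jS_{Q_j}$, where the $Q_j$ are the caps from one of the $O(\log N)$ levels.

Put $g_j=S_{Q_j}f$. The Fourier transform of $g_ig_j$ vanishes outside $Q_i+Q_j$. As in \cite{Fef73,Cor77}, Plancherel's theorem and Lemma~\ref{l:sums} give
\[
\Big\|\sum_jg_j\Big\|_4^4=\Big\|\sum_{i,j}g_ig_j\Big\|_2^2\leq8N\sum_{i,j}\|g_ig_j\|_2^2=8N\bigg\|\Big(\sum_j|g_j|^2\Big)^{\frac12}\bigg\|_4^4 .
\]
Theorem~\ref{t:main} with $n=3$ and $m=16$ bounds the last square function by $N^{\frac18+\eta}\|f\|_4$. This proves the upper bound.

For the lower bound, let $N$ be large and let $B$ be the unit ball. The tangent planes at a suitable net of $\partial B$ bound a polyhedron $P\supset B$ with at most $N$ faces and $|P\setminus B|\lesssim1/N$. Let $g$ be the restriction of $\check\ind_B$ to $\{\rho<|x|<2\rho\}$. For large $\rho$, the asymptotics of Bessel functions give $\|g\|_2^2\sim\rho^{-1}$ and $\|g\|_4\lesssim\rho^{-5/4}$. Take $\rho=cN$ with $c$ small. Then
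\[
|\langle\check\ind_P,g\rangle|\geq\|g\|_2^2-|P\setminus B|^{\frac12}\|g\|_2\gtrsim\rho^{-1},
\]
so $\|\check\ind_P\|_{4/3}\gtrsim N^{1/4}$. Finally, $\check\ind_P=S_Pf$ for a Schwartz function $f$ independent of $N$, and $S_P$ has the same norm on $L^{4/3}$ as on $L^4$.
\end{proof}

\end{document}
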